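\documentclass[10pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\R}{\mathcal R}
\newcommand{\D}{\mathcal D}

\begin{document}
\title{A solution to the Aharoni--Howard conjecture, and the Erd\H{o}s matching problem for every matching number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Families $\F_1,\dots,\F_s$ are cross-dependent if there is no choice of pairwise disjoint sets $F_i\in\F_i$.
Such families are a basic tool for the Erd\H{o}s Matching Conjecture and the Erd\H{o}s--Kleitman problem, whose recent solutions require $s$ to be large.
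We give a method that works for every $s$.
Aharoni and Howard conjectured that cross-dependent families in $[n]^k$ satisfy $\min_i|\F_i|\le(s-1)n^{k-1}$; this was known for $s\ge470$.
We prove the conjecture in full and find the extremal families when $n>s$.
For all $k$ and $s$, we also prove the rainbow Erd\H{o}s Matching Conjecture when $n\ge(2s-1)k-s+1$, and the Erd\H{o}s Matching Conjecture itself when $n\ge\frac95sk$.
Finally, among any $s$ cross-dependent non-uniform families, one has $\frac1s$-biased measure less than $1-e^{-2}$.
Averaging gives only $1-1/s$, and no constant below $1-e^{-1}$ is possible.
\end{abstract}

\section{Introduction}\label{sec:intro}

We write $[n]=\{1,\dots,n\}$, and we use $2^X$ and $\binom Xk$ for the families of all subsets and of all $k$-subsets of $X$.
The \emph{matching number} $\nu(\F)$ is the largest number of pairwise disjoint members of a family $\F$.
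A \emph{rainbow matching} for $\F_1,\dots,\F_s$ is a choice of pairwise disjoint sets $F_1\in\F_1,\dots,F_s\in\F_s$.
If there is none, the families are \emph{cross-dependent}.
When all of them equal a family $\F$ of nonempty sets, this just says that $\nu(\F)<s$.

For $n\ge ks$, let $e_k(n,s)$ be the largest size of a family $\F\subseteq\binom{[n]}k$ with $\nu(\F)<s$.
The $k$-sets meeting $[s-1]$ form such a family, of size
\[
 M(n,k,s)\coloneqq\binom nk-\binom{n-s+1}k .
\]
The Erd\H{o}s Matching Conjecture \cite{Erdos} states that $e_k(n,s)=\max\{M(n,k,s),\binom{ks-1}k\}$.
The same question for $\F\subseteq2^{[n]}$ is the Erd\H{o}s--Kleitman problem \cite{Kleitman}, and its answer is denoted by $e(n,s)$.

Both problems have recently been solved for large $s$.
Chi and Wang \cite{CW} proved the formula for $e(n,s)$ conjectured by Frankl and Kupavskii \cite{FKnon}, for fixed $\lfloor n/s\rfloor\ge3$ and large $s$; see also \cite{KS}.
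After work of Cao, Liu and Zhang \cite{CLZ}, Chi, Sun and Wang \cite{CSW} proved the Erd\H{o}s Matching Conjecture for $s\ge s_0(k)$.
Chi, Kupavskii, Sokolov and Wang \cite{CKSW} then determined $e(n,s)$ for $s\ge s_0(\lfloor n/s\rfloor)$.
These theorems do not apply when $s$ is fixed and the sets are large.
For arbitrary $k$ and $s$, the benchmark is still the following result.

\begin{theorem}[Frankl \cite{Frankl13}]\label{thm:frankl}
If $n\ge(2s-1)k-s+1$, then $e_k(n,s)=M(n,k,s)$.
\end{theorem}

Frankl and Kupavskii \cite{FK22} extended the range to about $n\ge\frac53sk$, but again only for large $s$.
Both proofs pass to cross-dependent families and intersect them with a random matching.
Averaging over this matching works for every $s$ but is wasteful.
Concentration recovers much of the loss, but it needs $s$ to be large.

The cleanest instance of this difficulty is the partite version of the problem.
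Regard $[n]^k$ as the complete $k$-partite hypergraph, so that two tuples are disjoint if they differ in every coordinate.
For $j\in[k]$ and $S\in\binom{[n]}{s-1}$, put
\[
 \D(j,S)\coloneqq\{x\in[n]^k: x_j\in S\}.
\]
This family has $(s-1)n^{k-1}$ members, and no $s$ of them are pairwise disjoint.

\begin{conjecture}[Aharoni and Howard \cite{AH}]\label{conj}
If $\F_1,\dots,\F_s\subseteq[n]^k$ and $|\F_i|>(s-1)n^{k-1}$ for all $i$, then there is a rainbow matching.
\end{conjecture}

Aharoni and Howard proved this for $k\le3$, and Lu and Yu \cite{LY} proved it for $n>3(s-1)(k-1)$.
Using concentration, Kiselev and Kupavskii \cite{KK} proved it for all $s\ge470$.
Our main theorem settles the conjecture, in a form that allows the families to have different sizes.

\begin{theorem}\label{thm:main}
Let $n\ge s\ge2$ and $k\ge1$.
Let $\F_1,\dots,\F_s\subseteq[n]^k$ be cross-dependent, and put $\alpha_i=|\F_i|/n^k$. Then
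\begin{equation}\label{eq:main}
 \sum_{i=1}^s\frac{1-\alpha_i}{1+(n-s)\alpha_i}\ge1 .
\end{equation}
In particular, $\min_i|\F_i|\le(s-1)n^{k-1}$.
If $n>s$, this last bound is attained if and only if $\F_1=\dots=\F_s=\D(j,S)$ for some $j\in[k]$ and $S\in\binom{[n]}{s-1}$.
\end{theorem}

For $s=2$, inequality \eqref{eq:main} reads $(n-1)^2\alpha_1\alpha_2\le(1-\alpha_1)(1-\alpha_2)$, which is Hoffman's eigenvalue bound.
So \eqref{eq:main} extends that bound to any number of families.
The condition $n>s$ is needed for uniqueness: when $n=s=2$, any family with one tuple from each antipodal pair is extremal.

The method also applies to $\binom{[n]}k$.
The rainbow version of the Erd\H{o}s Matching Conjecture, due to Aharoni and Howard \cite{AH} and to Huang, Loh and Sudakov \cite{HLS}, says that cross-dependent $k$-uniform families cannot all be larger than $\max\{M(n,k,s),\binom{ks-1}k\}$.
It was proved for $n>3k^2s$ in \cite{HLS}, and for $n\ge Csk$ with a large constant $C$ in \cite{KLLM}.
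It is also known for $n>3esk$ when $s>10^7$ \cite{Kupavskii}, and for $n\ge2sk$ when $n$ is large in terms of $k$ \cite{LWY}.
We prove it in the whole range of Theorem~\ref{thm:frankl}.

\begin{theorem}\label{thm:rainbow}
Let $k\ge1$, $s\ge2$ and $n\ge(2s-1)k-s+1$.
If $\F_1,\dots,\F_s\subseteq\binom{[n]}k$ are cross-dependent, then $\min_i|\F_i|\le M(n,k,s)$.
\end{theorem}

For a single family we go below the leading constant $2$ of Theorem~\ref{thm:frankl}, with no assumption that $s$ is large.

\begin{theorem}\label{thm:emc}
Let $k\ge1$, $s\ge2$ and $n\ge\frac95sk$. Then $e_k(n,s)=M(n,k,s)$.
\end{theorem}

Our last theorem concerns non-uniform families.
For $\F\subseteq2^{[n]}$, let $\mu_p(\F)$ be the probability that $\F$ contains a random set in which each element appears independently with probability $p$.
The critical value is $p=1/s$.
For $p>1/s$, the sets with more than $n/s$ elements have measure tending to $1$, although no $s$ of them are pairwise disjoint.
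At $p=1/s$, averaging over random partitions shows that one of any $s$ cross-dependent families misses measure at least $1/s$.
We replace $1/s$ by an absolute constant.

\begin{theorem}\label{thm:biased}
Let $s\ge2$, let $\F_1,\dots,\F_s\subseteq2^{[n]}$ be cross-dependent, and put $q_i=1-\mu_{1/s}(\F_i)$. Then
\[
 \sum_{i=1}^s\frac1{\log(1/q_i)}>\frac s2 .
\]
In particular, $q_i>e^{-2}$ for some $i$.
\end{theorem}

Here $\log$ is the natural logarithm, and a summand equals $0$ if $q_i=0$ and $\infty$ if $q_i=1$.
The sets meeting $[s-1]$ miss measure $(1-1/s)^{s-1}$, so $e^{-2}$ cannot be replaced by a constant larger than $e^{-1}$.
Babichenko, Feldman, Holzman and Narayan \cite{BFHN} met the same question in fair division.
They obtained the constant $1/(2e)$ assuming the rainbow Erd\H{o}s Matching Conjecture.
Theorem~\ref{thm:biased} gives their statement unconditionally, with a smaller constant (Corollary~\ref{cor:fair}).

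We stress what is not proved here.
We do not determine $e(n,s)$ for small $s$, and Theorems~\ref{thm:rainbow} and~\ref{thm:emc} do not reach the conjectured range.
For $n=(m+1)s-\ell$ and $2\le\ell\le5s/9$, Theorem~\ref{thm:emc} gives $e_m(n,\ell)=M(n,m,\ell)$ for all $m$ and $s$.
This is the uniform statement behind the conjecture treated in \cite{CW}, but it does not control families that omit $(m+1)$-sets.

Section~\ref{sec:lems} recalls three standard tools.
Section~\ref{sec:setup} introduces the cost functions on which the method rests.
We prove Theorem~\ref{thm:main} in Section~\ref{sec:main}, Theorems~\ref{thm:rainbow} and~\ref{thm:emc} in Section~\ref{sec:uniform}, and Theorem~\ref{thm:biased} in Section~\ref{sec:biased}.
One numerical estimate is left to Appendix~\ref{app}.

\section{Definitions and lemmas}\label{sec:lems}

The \emph{density} of $\G\subseteq\binom Vr$ is $|\G|/\binom{|V|}r$.
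Its \emph{shadow} $\partial\G$ consists of the $(r-1)$-sets contained in a member of $\G$; in particular $\partial\{\emptyset\}=\emptyset$.
If $V$ is a set of integers, $\G$ is \emph{shifted} if replacing an element of a member by a smaller element of $V$ outside that member always gives a member.

\begin{lemma}[see \cite{HLS}]\label{lem:shift}
If $\F_1,\dots,\F_s\subseteq\binom{[n]}k$ are cross-dependent, then there are shifted cross-dependent families $\F_1',\dots,\F_s'\subseteq\binom{[n]}k$ with $|\F_i'|=|\F_i|$ for all $i$.
If the $\F_i$ are all equal, the $\F_i'$ may be taken all equal.
\end{lemma}

The next lemma follows by counting pairs $(T,G)$ with $T\subset G\in\G$ and $|T|=r-1$.

\begin{lemma}[local LYM inequality]\label{lem:lym}
If $\G\subseteq\binom Vr$ and $0\le r\le|V|$, then $(|V|-r+1)|\partial\G|\ge r|\G|$.
For $r\ge1$, this says that the density of $\partial\G$ is at least that of $\G$.
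\end{lemma}

\begin{lemma}[Birkhoff and von Neumann]\label{lem:birkhoff}
Let $(x_{iv})$ be a nonnegative $s\times n$ matrix with all row sums equal to $1$ and all column sums at most $1$.
Then there is a random sequence $v_1,\dots,v_s$ of distinct elements of $[n]$ with $\Pr(v_i=v)=x_{iv}$ for all $i$ and $v$.
\end{lemma}

\section{Cost setup}\label{sec:setup}

We build all $s$ members of a rainbow matching at the same time, one coordinate or one vertex per step.
Each partial member has a cost, which depends on the ways it can still be completed, and we never let the total cost increase.
This is the method of conditional expectations of Erd\H{o}s and Selfridge \cite{ES}, applied to a tilted measure (a Doob transform).
The key point is to choose costs that also bound the probability with which a family asks for any given vertex.
A small total cost then guarantees that all requests can be met together.

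For $\lambda\ge0$ and $\alpha\in[0,1]$, define
\[
 \varphi_\lambda(\alpha)\coloneqq\frac{1-\alpha}{1+\lambda\alpha}.
\]
This function decreases strictly from $\varphi_\lambda(0)=1$ to $\varphi_\lambda(1)=0$, and
\begin{equation}\label{eq:value}
 \varphi_\lambda\Bigl(\frac{s-1}{s+\lambda}\Bigr)=\frac1s .
\end{equation}

\begin{lemma}\label{lem:tilt}
Let $(p_v)$ be a probability vector with positive entries, let $a_v\in[0,1]$, and put $\alpha=\sum_vp_va_v$.
Then the numbers $x_v=p_v(1+\lambda a_v)/(1+\lambda\alpha)$ are positive and satisfy
\[
 \sum_vx_v=1,\qquad \sum_vx_v\varphi_\lambda(a_v)=\varphi_\lambda(\alpha),\qquad x_v\le p_v\bigl(1+\lambda\varphi_\lambda(\alpha)\bigr).
\]
The inequality is strict if $\lambda>0$ and $a_v<1$.
\end{lemma}

\begin{proof}
The first identity is clear, and the second follows from $x_v\varphi_\lambda(a_v)=p_v(1-a_v)/(1+\lambda\alpha)$.
For the inequality, note that $1+\lambda\varphi_\lambda(\alpha)=(1+\lambda)/(1+\lambda\alpha)$.
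\end{proof}

Theorem~\ref{thm:main} needs only this lemma. The rest of the section prepares for the uniform results.

Fix $r\ge1$, $s\ge2$ and a set $V$ of $N>sr$ integers. Put
\begin{equation}\label{eq:t}
 t\coloneqq N/r,\qquad\lambda\coloneqq t-s>0,\qquad\varphi\coloneqq\varphi_\lambda .
\end{equation}
A family has \emph{type I} if it is a shifted subfamily of $\binom Vr$, and \emph{type II} if it is any subfamily of $\binom V{r+1}$.
Its \emph{cost} is
\[
 c(\G)\coloneqq\frac{1+\lambda\varphi(\alpha)}t\quad\text{(type I, density $\alpha$)},\qquad
 c(\G)\coloneqq\frac{|\partial\G|}{|\G|+|\partial\G|}\quad\text{(type II)} .
\]
An empty family of type II has cost $1$.

\begin{lemma}\label{lem:cost}
If each of $\G_1,\dots,\G_s$ has type I or type II and $\sum_ic(\G_i)<1$, then there is a rainbow matching.
\end{lemma}

When all families have type II, this is a rainbow form of Frankl's inequality $|\G|\le\nu(\G)|\partial\G|$ from \cite{Frankl13}.
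The treatment of type II below is related to the recursion for threshold budgets in the ``poorman'' bidding games of \cite{LLPSU}.

\begin{proof}
A \emph{position} consists of a final segment $W$ of $V$, of size $w\ge1$, and pairwise disjoint sets $S_1,\dots,S_s\subseteq V\setminus W$.
Let $r_i$ be the uniformity of $\G_i$ minus $|S_i|$, and put
\[
 \R_i\coloneqq\{T\subseteq W:S_i\cup T\in\G_i\}\subseteq\binom W{r_i}.
\]
We always keep $r_i\ge0$, and $r_i\le w$ for type I.
If $\G_i$ has type I, then $\R_i$ is shifted; we denote its density by $\alpha_i$ and put
\[
 c_i\coloneqq\frac{r_i+r\lambda\varphi(\alpha_i)}w .
\]
If $\G_i$ has type II, we put $c_i\coloneqq|\partial\R_i|/(|\R_i|+|\partial\R_i|)$, or $c_i\coloneqq1$ if $\R_i$ is empty.
A position is \emph{good} if $\sum_ic_i<1$.
The position with $W=V$ and all $S_i$ empty is good, because there $c_i=c(\G_i)$.

\begin{claim}\label{cl:nonempty}
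In a good position, every $\R_i$ is nonempty.
\end{claim}

\begin{proof}
For type II this is immediate.
Let $d$ be the number of families of type II.
Since $w\le N-\sum_i|S_i|$, we have
\[
 w-\sum_ir_i\le N-(sr+d)=r\lambda-d .
\]
For type II, Lemma~\ref{lem:lym} gives $(w+1)c_i\ge r_i$, and hence $wc_i\ge r_i-1$. Therefore
\[
 w>w\sum_ic_i\ge\sum_ir_i-d+r\lambda\sum_{\text{type I}}\varphi(\alpha_i).
\]
The two displays show that $\sum_{\text{type I}}\varphi(\alpha_i)<1$, so no $\alpha_i$ is zero.
\end{proof}

\begin{claim}\label{cl:step}
If there is a good position with $w\ge2$, then there is one with $w-1$ in place of $w$.
\end{claim}

\begin{proof}
Let $v=\min W$. We shall define numbers $\pi_i\in[0,c_i]$.
We remove $v$ from $W$ and add it to at most one of the sets $S_i$, choosing $S_i$ with probability $\pi_i$.
This is possible because $\sum_i\pi_i<1$.
It suffices to choose each $\pi_i$ so that the new cost $c_i'$ has expectation at most $c_i$.
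The new value of $\R_i$ is
\[
 \R_i^1=\{T\setminus\{v\}:v\in T\in\R_i\}\qquad\text{or}\qquad \R_i^0=\{T\in\R_i:v\notin T\},
\]
according to whether $S_i$ receives $v$ or not.

If $r_i=0$, then $\R_i=\{\emptyset\}$ by Claim~\ref{cl:nonempty}. We take $\pi_i=0$, and then $c_i'=c_i=0$.
Assume from now on that $r_i\ge1$.

\medskip
\noindent\textbf{Type I.}
Take $\pi_i=c_i$. Since $c_i<1$, we have $r_i\le w-1$.
Let $a_1$ and $a_0$ be the densities of $\R_i^1$ and $\R_i^0$ on $W\setminus\{v\}$, and put $p_1=r_i/w$ and $p_0=1-p_1$.
Then $\alpha_i=p_1a_1+p_0a_0$.
Shiftedness gives $\partial\R_i^0\subseteq\R_i^1$, so $a_1\ge a_0$ by Lemma~\ref{lem:lym}.
With $x_1,x_0$ as in Lemma~\ref{lem:tilt}, we have
\[
 x_1\le\frac{r_i}w\bigl(1+\lambda\varphi(\alpha_i)\bigr)\le c_i=\pi_i ,
\]
because $r_i\le r$. As $\varphi(a_1)\le\varphi(a_0)$, it follows that
\[
 \pi_i\varphi(a_1)+(1-\pi_i)\varphi(a_0)\le x_1\varphi(a_1)+x_0\varphi(a_0)=\varphi(\alpha_i).
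\]
The new value of $r_i$ has expectation $r_i-c_i$. Hence
\[
 \mathbb E c_i'\le\frac{r_i-c_i+r\lambda\varphi(\alpha_i)}{w-1}=\frac{wc_i-c_i}{w-1}=c_i .
\]

\noindent\textbf{Type II.}
For $j\in\{0,1\}$, put $f_j=|\R_i^j|$ and $g_j=|\partial\R_i^j|$.
Exactly $g_1$ members of $\partial\R_i$ contain $v$. Let $g$ be the number of the others.
These others include $\R_i^1$ and $\partial\R_i^0$, so $g\ge\max\{f_1,g_0\}$.
With $Z=f_0+f_1+g_1+g$, we have $c_i=(g_1+g)/Z$. Take
\[
 \pi_i=\frac{f_1+g_1}Z\le c_i .
\]
The event that $S_i$ receives $v$ contributes $g_1/Z$ to $\mathbb Ec_i'$; this includes the case $f_1=0$, where $\pi_i=g_1=0$.
The opposite event has probability $(f_0+g)/Z$.
If $f_0=0$, it contributes $g/Z$. If $f_0>0$, it contributes
\[
 \frac{f_0+g}Z\cdot\frac{g_0}{f_0+g_0}\le\frac gZ,
\]
since $g_0\le g$. Thus $\mathbb Ec_i'\le c_i$.
\end{proof}

By Claim~\ref{cl:step}, there is a good position with $W=\{v\}$.
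By Claim~\ref{cl:nonempty}, each $\R_i$ is then $\{\emptyset\}$ or $\{\{v\}\}$.
In the second case $c_i\ge1/2$, so this case occurs for at most one $i$.
Adding $v$ to that $S_i$, if there is one, gives a rainbow matching.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In this section $\lambda=n-s$ and $\varphi=\varphi_\lambda$.
For $v\in[n]$, let
\[
 \F_i(v)\coloneqq\{y\in[n]^{k-1}:(v,y)\in\F_i\},\qquad \alpha_i(v)\coloneqq|\F_i(v)|/n^{k-1}.
\]
The average of $\alpha_i(v)$ over $v$ is $\alpha_i$.
If $v_1,\dots,v_s$ are distinct, then $\F_1(v_1),\dots,\F_s(v_s)$ are cross-dependent.
We allow $k=0$, where the only tuple is empty and is disjoint from itself.

\subsection{Proof of the inequality}

We prove \eqref{eq:main} by induction on $k$.
If $k=0$, some $\F_i$ is empty, and its summand equals $1$.

Let $k\ge1$. By the induction hypothesis and Lemma~\ref{lem:birkhoff}, every nonnegative $s\times n$ matrix $(y_{iv})$ with row sums $1$ and column sums at most $1$ satisfies
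\begin{equation}\label{eq:LP}
 \sum_{i,v}y_{iv}\,\varphi(\alpha_i(v))\ge1 .
\end{equation}
Suppose that $\sum_i\varphi(\alpha_i)\le1$, as otherwise there is nothing to prove. Define
\[
 x_{iv}\coloneqq\frac{1+\lambda\alpha_i(v)}{n(1+\lambda\alpha_i)} .
\]
By Lemma~\ref{lem:tilt}, the rows of this matrix sum to $1$, and its columns satisfy
\begin{equation}\label{eq:column}
 \sum_ix_{iv}\le\frac1n\sum_i\bigl(1+\lambda\varphi(\alpha_i)\bigr)\le\frac{s+\lambda}n=1 .
\end{equation}
So \eqref{eq:LP} applies to it, and Lemma~\ref{lem:tilt} gives
\[
 \sum_i\varphi(\alpha_i)=\sum_{i,v}x_{iv}\,\varphi(\alpha_i(v))\ge1 .
\]
This proves \eqref{eq:main}.
If every $\alpha_i$ exceeded $(s-1)/n$, then every summand would be less than $1/s$ by \eqref{eq:value}.
Hence $\min_i|\F_i|\le(s-1)n^{k-1}$, and Conjecture~\ref{conj} follows.

\subsection{Completion of the proof and equality cases}

The families $\D(j,S)$ attain the bound.
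Conversely, let $n>s$ and $\min_i|\F_i|=(s-1)n^{k-1}$. We use induction on $k$.
By \eqref{eq:main} and \eqref{eq:value}, we have $\alpha_i=(s-1)/n$ for all $i$.
Thus $(x_{iv})$ attains equality in \eqref{eq:LP}.

Call $v$ \emph{full} if $\alpha_i(v)=1$ for all $i$, and let $u\le s-1$ be the number of full values.
If $v$ is not full, then \eqref{eq:column} is strict, because $\lambda>0$.
All entries $x_{iv}$ are positive.
So in any row we may move a small amount between two non-full columns, in either direction, and \eqref{eq:LP} still applies.
It follows that $\alpha_i(v)$ takes the same value at all non-full $v$. This value must be
\[
 \beta=\frac{s-1-u}{n-u}.
\]

If $u=s-1$, then $\beta=0$ and $\F_i=\D(1,S)$ for all $i$, where $S$ is the set of full values.
This is the only possibility when $k=1$, since then $\beta\in\{0,1\}$ and $\beta<1$.
Assume now that $k\ge2$ and $u<s-1$.

Suppose that $u>0$. Choose distinct $v_1,\dots,v_s$ with $v_1,\dots,v_u$ full.
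The $s-u\ge2$ families $\F_i(v_i)$ with $i>u$ have density $\beta>(s-u-1)/n$.
By the bound already proved, they have a rainbow matching.
The other $u$ families $\F_i(v_i)$ equal $[n]^{k-1}$ and $n\ge s$, so this matching extends to all $s$ families.
This contradicts cross-dependence.

Hence $u=0$, and every $\F_i(v)$ has density $(s-1)/n$.
For distinct $v_1,\dots,v_s$, the induction hypothesis shows that the families $\F_i(v_i)$ all equal one family $\D(j,S)\subseteq[n]^{k-1}$.
In particular, $\F_i(v)=\F_{i'}(v')$ whenever $i\ne i'$ and $v\ne v'$.
Since $n\ge3$, these relations force all the families $\F_i(v)$ to coincide.
Therefore $\F_i=\D(j+1,S)$ for all $i$. \qed

\section{Proofs of Theorems~\ref{thm:rainbow} and~\ref{thm:emc}}\label{sec:uniform}

Both theorems are immediate for $k=1$, so let $k\ge2$.
We use the notation \eqref{eq:t} with
\[
 V=[n]\setminus[s],\qquad N=n-s,\qquad r=k-1 .
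\]
The hypothesis of either theorem gives $N>sr$.
Following Frankl \cite{Frankl13}, we split a shifted family $\F\subseteq\binom{[n]}k$ according to intersections with $[s]$.
For $j\in[s]$, put
\[
 \F(j)\coloneqq\Bigl\{T\in\binom Vr:T\cup\{j\}\in\F\Bigr\},\qquad \F(\emptyset)\coloneqq\F\cap\binom Vk .
\]
Then $\F(j)$ has type I and $\F(\emptyset)$ has type II. Define
\[
 c_j(\F)\coloneqq\min\{c(\F(j)),\,c(\F(\emptyset))\}.
\]
Let $\alpha_j$ be the density of $\F(j)$, and put $b\coloneqq|\F(\emptyset)|/\binom Nr$.
Shiftedness gives $\alpha_1\ge\dots\ge\alpha_s$ and $\partial\F(\emptyset)\subseteq\F(s)$.

\begin{lemma}\label{lem:front}
Let $\F$ be shifted with $|\F|>M(n,k,s)$. Suppose that one of the following holds:
\[
 \begin{array}{ll}
  \text{Case I:} & \alpha_s>(s-1)/t,\\[1mm]
  \text{Case II:}& t(1+\lambda\alpha_s)\le(\lambda+1)^2 .
 \end{array}
\]
Then $\sum_{j=1}^sc_j(\F)<1$.
\end{lemma}

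Define $\psi_j$ by $c_j(\F)=(1+\lambda\psi_j)/t$.
As $t=s+\lambda$, the conclusion of the lemma is equivalent to $\sum_j\psi_j<1$.
We always have $\psi_j\le\varphi(\alpha_j)$.

\subsection{Proof of Case I}

By \eqref{eq:value}, we have $\psi_j\le\varphi(\alpha_j)\le\varphi(\alpha_s)<1/s$ for every $j$. \qed

\subsection{Proof of Case II}

The $k$-sets meeting $[s-1]$ consist of all $k$-sets with at least two elements in $[s]$, together with $(s-1)\binom Nr$ further sets.
So $|\F|>M(n,k,s)$ implies $b+\sum_j\alpha_j>s-1$, that is,
\[
 \sum_{j=1}^s(1-\alpha_j)<1+b .
\]
It is therefore enough to prove that
\begin{equation}\label{eq:psi}
 (1+b)\psi_j\le1-\alpha_j\qquad\text{for all }j\in[s].
\end{equation}
If $b\le\lambda\alpha_j$, this follows from $\psi_j\le\varphi(\alpha_j)=(1-\alpha_j)/(1+\lambda\alpha_j)$.

Suppose that $b>\lambda\alpha_j$, and write $\alpha=\alpha_s$.
Then $\F(\emptyset)$ is nonempty and its shadow lies in $\F(s)$.
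Hence $\alpha>0$ and $c_j(\F)\le\alpha/(\alpha+b)$.
The function $x\mapsto(1+x)/(\alpha+x)$ is nonincreasing for $x\ge0$, and $b>\lambda\alpha$. Thus
\[
 (1+b)\,t\,c_j(\F)\le\frac{t\alpha(1+b)}{\alpha+b}\le\frac{t(1+\lambda\alpha)}{1+\lambda}\le\lambda+1 .
\]
Subtracting $1+b$, we obtain $(1+b)\lambda\psi_j\le\lambda-b<\lambda(1-\alpha_j)$.
This proves \eqref{eq:psi}, and with it Lemma~\ref{lem:front}. \qed

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:rainbow}]
Suppose that $|\F_i|>M(n,k,s)$ for all $i$. By Lemma~\ref{lem:shift}, we may assume that the families are shifted.
The hypothesis on $n$ says that $t\ge2s-1$, or equivalently $\lambda+1\ge s$.
If a family is not in Case I, then
\[
 t(1+\lambda\alpha_s)\le t+\lambda(s-1)=s(\lambda+1)\le(\lambda+1)^2,
\]
so it is in Case II. Hence $\sum_jc_j(\F_i)<1$ for every $i$.

Averaging over the permutations of $[s]$, we find a permutation $\sigma$ with $\sum_ic_{\sigma(i)}(\F_i)<1$.
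Let $\G_i$ be whichever of $\F_i(\sigma(i))$ and $\F_i(\emptyset)$ has the smaller cost.
Lemma~\ref{lem:cost} gives pairwise disjoint sets $T_i\in\G_i$.
Add $\sigma(i)$ to $T_i$ whenever $\G_i$ has type I.
The result is a rainbow matching for $\F_1,\dots,\F_s$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:emc}]
We use induction on $k$, applying the hypothesis to $\F(s)$; this idea comes from \cite{FK22}.
Suppose that $\nu(\F)<s$ and $|\F|>M(n,k,s)$. By Lemma~\ref{lem:shift}, we may assume that $\F$ is shifted.
If $T_1,\dots,T_s\in\F(s)$ were pairwise disjoint, then the sets $T_j\cup\{j\}$ would be pairwise disjoint members of $\F$.
So $\nu(\F(s))<s$.
Since $N\ge\frac95sr$, the induction hypothesis and Lemma~\ref{lem:numerics} give
\[
 1-\alpha_s\ge\frac{\binom{N-s+1}r}{\binom Nr}\ge\frac{(s-1)(\lambda+1)}{t\lambda}.
\]
Consequently
\[
 t(1+\lambda\alpha_s)\le t(\lambda+1)-(s-1)(\lambda+1)=(\lambda+1)^2 .
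\]
Thus Case II holds and $\sum_jc_j(\F)<1$.
As in the preceding proof, with $\sigma$ the identity, Lemma~\ref{lem:cost} yields $s$ pairwise disjoint members of $\F$.
This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:biased}}\label{sec:biased}

Put $p=1/s$ and $\theta=1-p$, so that $p\le\theta$.
At this density the natural requests of the $s$ families already add up to $1$, and there is no room for a tilt.
We instead give each vertex to the family that gains most from it.
For $\F\subseteq2^{[n]}$, define
\[
 q(\F)\coloneqq1-\mu_p(\F),\qquad h(\F)\coloneqq\frac2{\log(1/q(\F))}\in[0,\infty].
\]
For $n\ge1$, let $\F^0=\{A\in\F:n\notin A\}$ and $\F^1=\{A\setminus\{n\}:n\in A\in\F\}$, both regarded as families on $[n-1]$.

\begin{lemma}\label{lem:onestep}
Let $\F$ be closed under taking supersets, and suppose that $h\coloneqq h(\F)\le s$.
Then $L\coloneqq h(\F^0)-h$ and $K\coloneqq h-h(\F^1)$ are finite and nonnegative.
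Moreover, if $\Gamma\ge L+K$ and $\eta=\min\{1,\theta\Gamma\}$, then
\[
 L\le p\Gamma\bigl(1+\eta(h-1)\bigr).
\]
\end{lemma}

\begin{proof}
Write $q,q_0,q_1$ for $q(\F),q(\F^0),q(\F^1)$. Then $q=\theta q_0+pq_1$ and $q_1\le q\le q_0$.
Since $h\le s$, we have $q\le e^{-2p}<\theta$, and so $q_0<1$. This proves the first assertion.
If $q_0=q_1$, then $L=0$ and the second assertion is clear.
Assume that $q_0>q_1$, so that $L>0$ and $0<K\le h$.

We first show that
\begin{equation}\label{eq:key}
 \theta L-pK\le\frac{(h-1)LK}{h^2}.
\end{equation}
For $z\in[0,1]$ and $0\le x\le y\le1$, we have
\begin{equation}\label{eq:power}
 (1+x)^z-(1-y)^z\ge z(x+y).
\end{equation}
Indeed, the difference of the two sides is nondecreasing in $y$, so we may take $y=x$.
The difference then vanishes at $x=0$, and its derivative $z\bigl((1+x)^{z-1}+(1-x)^{z-1}-2\bigr)$ is nonnegative by convexity.

Put $\Delta=(q_0-q_1)/q$. Then $q_0/q=1+p\Delta$ and $q_1/q=1-\theta\Delta$, so $0<p\Delta\le\theta\Delta\le1$. Also
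\[
 \log(1+p\Delta)=\frac{2L}{h(h+L)},\qquad-\log(1-\theta\Delta)=\frac{2K}{h(h-K)},
\]
where both sides of the second equation are infinite if $q_1=0$.
Integrate \eqref{eq:power} over $z\in[0,1]$ with $x=p\Delta$ and $y=\theta\Delta$, using $\int_0^1(1+x)^z\,dz=x/\log(1+x)$. This gives
\[
 \frac{p\Delta\,h(h+L)}{2L}-\frac{\theta\Delta\,h(h-K)}{2K}\ge\frac\Delta2 .
\]
Equivalently, $h^2(p/L-\theta/K)+h\ge1$, which is \eqref{eq:key}.

Now put $\rho=1+\eta(h-1)$, a number between $1$ and $h$, and suppose that $L>p\Gamma\rho$. Then
\[
 \theta L-pK=L-p(L+K)\ge L-p\Gamma>L\Bigl(1-\frac1\rho\Bigr)=\frac{L\eta(h-1)}\rho .
\]
Together with \eqref{eq:key}, this yields
\begin{equation}\label{eq:contra}
 (h-1)\Bigl(\frac K{h^2}-\frac\eta\rho\Bigr)>0 .
\end{equation}
In particular, $h\ne1$.

If $h>1$, then $1\le\rho\le h$ and $K\le\Gamma-L<\theta\Gamma$.
As also $K\le h$, we get $K\le\eta h$.
Hence $K/h^2\le\eta/h\le\eta/\rho$, contradicting \eqref{eq:contra}.

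If $h<1$, then $\rho\ge h$, and \eqref{eq:key} gives $K\ge\theta L/p>\theta\Gamma\rho\ge\eta\rho$.
Hence $K/h^2>\eta\rho/h^2\ge\eta/\rho$, again contradicting \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:biased}]
We show by induction on $n$ that there is a rainbow matching whenever $\sum_ih(\F_i)\le s$.
If $n=0$, then every $\F_i$ equals $\{\emptyset\}$, since otherwise $h(\F_i)=\infty$.

Let $n\ge1$. Adding supersets does not increase $h$ and does not affect cross-dependence, so we may assume that each $\F_i$ is closed under taking supersets.
Let $h_i,L_i,K_i$ be the quantities of Lemma~\ref{lem:onestep} for $\F_i$.
Choose $j$ maximizing $L_j+K_j$, and let $\Gamma$ be this maximum. The lemma gives
\[
 \sum_iL_i\le p\Gamma\Bigl(s+\eta\Bigl(\sum_ih_i-s\Bigr)\Bigr)\le\Gamma .
\]
Therefore
\[
 h(\F_j^1)+\sum_{i\ne j}h(\F_i^0)=\sum_ih_i+\sum_iL_i-\Gamma\le s .
\]
By induction, $\F_j^1$ and the families $\F_i^0$ with $i\ne j$ have a rainbow matching.
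Adding $n$ to its $j$-th member completes the proof.
\end{proof}

In the language of \cite{BFHN}, the following corollary says that the $e^{-2}$-quantile share is universally feasible.

\begin{corollary}\label{cor:fair}
Let $f_1,\dots,f_s\colon2^{[n]}\to\mathbb R$ be nondecreasing under inclusion, where $s\ge2$, and let $X$ have distribution $\mu_{1/s}$.
Then $[n]$ has a partition $A_1,\dots,A_s$ with $\Pr\bigl(f_i(X)\le f_i(A_i)\bigr)\ge e^{-2}$ for every $i$.
\end{corollary}

\begin{proof}
Let $\F_i$ consist of the sets $A$ with $\Pr(f_i(X)\le f_i(A))\ge e^{-2}$.
Considering a non-member with the largest value of $f_i$, if there is one, shows that $q(\F_i)<e^{-2}$.
Theorem~\ref{thm:biased} gives a rainbow matching, and the unused elements may be added to any of its members.
\end{proof}

\appendix

\section{Numerical estimate in the proof of Theorem~\ref{thm:emc}}\label{app}

\begin{lemma}\label{lem:numerics}
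Let $r\ge1$, $s\ge2$ and $N\ge\frac95s(r+1)-s$, and put $t=N/r$ and $\lambda=t-s$. Then
\[
 \frac{\binom{N-s+1}r}{\binom Nr}>\frac9{16}\ge\frac{(s-1)(\lambda+1)}{t\lambda}.
\]
\end{lemma}

\begin{proof}
Put $x=(9r-1)/5$. Then $N\ge s(x+1)$, and so $N-r+1\ge(s-1)(x+1)$. Hence
\[
 \frac{\binom{N-s+1}r}{\binom Nr}=\prod_{i=0}^{r-1}\Bigl(1-\frac{s-1}{N-i}\Bigr)\ge\Bigl(1+\frac1x\Bigr)^{-r}.
\]
The logarithmic mean of $x$ and $x+1$ is at least their geometric mean, so $\log(1+1/x)\le1/\sqrt{x(x+1)}$.
Moreover, $x(x+1)=(81r^2+27r-4)/25>(9r/5)^2$.
The product is therefore at least $e^{-5/9}>0.57>9/16$.

For the second inequality, $t\ge9s/5$ and $\lambda\ge4s/5$ give
\[
 \frac{(s-1)(\lambda+1)}{t\lambda}\le\frac59\Bigl(1-\frac1s\Bigr)\Bigl(1+\frac5{4s}\Bigr)\le\frac59\cdot\frac{81}{80}=\frac9{16},
\]
because $(1-y)(1+5y/4)$ is largest at $y=1/10$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH}
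R. Aharoni and D. Howard,
A rainbow $r$-partite version of the Erd\H{o}s--Ko--Rado theorem,
\emph{Combin. Probab. Comput.} {\bf 26} (2017), 321--337.

\bibitem{BFHN}
Y. Babichenko, M. Feldman, R. Holzman and V. V. Narayan,
Fair division via quantile shares,
in \emph{Proc. 56th ACM Symposium on Theory of Computing}, 2024.

\bibitem{CLZ}
M. Cao, H. Liu and H. Zhang,
A near-optimal linear range for the Erd\H{o}s Matching Conjecture,
arXiv:2608.19118, 2026.

\bibitem{CKSW}
C. Chi, A. Kupavskii, G. Sokolov and Y. Wang,
Solution of the Erd\H{o}s--Kleitman matching problem for large matchings,
arXiv:2612.09792, 2026.

\bibitem{CSW}
C. Chi, S. Sun and Y. Wang,
A proof of the Erd\H{o}s Matching Conjecture for large matchings via sharp tail probability for sums of i.i.d.\ nonnegative random variables,
arXiv:2610.16203, 2026.

\bibitem{CW}
C. Chi and Y. Wang,
A solution to the Frankl--Kupavskii conjecture on the Erd\H{o}s--Kleitman matching problem,
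arXiv:2605.06389, 2026.

\bibitem{Erdos}
P. Erd\H{o}s,
A problem on independent $r$-tuples,
\emph{Ann. Univ. Sci. Budapest. E\"otv\"os Sect. Math.} {\bf 8} (1965), 93--95.

\bibitem{ES}
P. Erd\H{o}s and J. L. Selfridge,
On a combinatorial game,
\emph{J. Combin. Theory Ser. A} {\bf 14} (1973), 298--301.

\bibitem{Frankl13}
P. Frankl,
Improved bounds for Erd\H{o}s' Matching Conjecture,
\emph{J. Combin. Theory Ser. A} {\bf 120} (2013), 1068--1072.

\bibitem{FKnon}
P. Frankl and A. Kupavskii,
Families with no $s$ pairwise disjoint sets,
\emph{J. Lond. Math. Soc. (2)} {\bf 95} (2017), 875--894.

\bibitem{FK22}
P. Frankl and A. Kupavskii,
The Erd\H{o}s Matching Conjecture and concentration inequalities,
\emph{J. Combin. Theory Ser. B} {\bf 157} (2022), 366--400.

\bibitem{HLS}
H. Huang, P.-S. Loh and B. Sudakov,
The size of a hypergraph and its matching number,
\emph{Combin. Probab. Comput.} {\bf 21} (2012), 442--450.

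\bibitem{KLLM}
P. Keevash, N. Lifshitz, E. Long and D. Minzer,
Global hypercontractivity and its applications,
arXiv:2103.04604, 2021.

\bibitem{KK}
S. Kiselev and A. Kupavskii,
Rainbow matchings in $k$-partite hypergraphs,
\emph{Bull. Lond. Math. Soc.} {\bf 53} (2021), 360--369.

\bibitem{Kleitman}
D. J. Kleitman,
Maximal number of subsets of a finite set no $k$ of which are pairwise disjoint,
\emph{J. Combin. Theory} {\bf 5} (1968), 157--163.

\bibitem{Kupavskii}
A. Kupavskii,
Rainbow version of the Erd\H{o}s Matching Conjecture via concentration,
\emph{Comb. Theory} {\bf 3} (2023).

\bibitem{KS}
A. Kupavskii and G. Sokolov,
More on the Erd\H{o}s--Kleitman problem on matchings in set families,
arXiv:2605.04379, 2026.

\bibitem{LLPSU}
A. J. Lazarus, D. E. Loeb, J. G. Propp, W. R. Stromquist and D. H. Ullman,
Combinatorial games under auction play,
\emph{Games Econom. Behav.} {\bf 27} (1999), 229--264.

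\bibitem{LWY}
H. Lu, Y. Wang and X. Yu,
A better bound on the size of rainbow matchings,
\emph{J. Combin. Theory Ser. A} {\bf 195} (2023).

\bibitem{LY}
H. Lu and X. Yu,
On rainbow matchings for hypergraphs,
\emph{SIAM J. Discrete Math.} {\bf 32} (2018), 382--393.

\end{thebibliography}
\end{document}
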